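\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\vac}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\git}{/\!\!/}
\newcommand{\Hig}{\mathcal M_{\rm Higgs}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The Higgs branch conjecture in top dimension]{The Higgs branch conjecture for gauge theories, up to components of smaller dimension}
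\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{vertex superalgebras, associated varieties, BRST reduction, $\beta\gamma bc$ systems, Higgs branch, twistor lines}

\begin{abstract}
The chiral algebra $V$ of a four-dimensional $N=2$ superconformal gauge theory is a BRST reduction of a $\beta\gamma$ system. Beem and Rastelli conjectured that its associated variety $X_V$ is the Higgs branch. We prove this up to components of smaller dimension, for every gauge group and every matter representation such that the theory can be Higgsed to free fields: $X_V$ has a unique irreducible component of maximal dimension, and it is a component of the Higgs branch. We do not assume that $V$ is finitely generated. If the gauge group can be broken to a finite group, we also prove that the BRST cohomology vanishes in non-zero ghost number. The main tool is a general bound for the $C_2$--algebra of a self-dual vertex superalgebra in terms of the twistor lines through one point.
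\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the $C_2$--algebras of the vertex superalgebras obtained from free fields by BRST reduction. We determine the dimension of their associated varieties and identify the component on which this dimension is attained.

In \cite{A}, Adamovi\'c realized the simple $N=4$ superconformal vertex algebra with $c=-9$ inside a $\beta\gamma bc$ system and showed that it has only two irreducible modules in the category $\mathcal O$. He also introduced generalizations $\mathcal V^{(p)}$ and $\mathcal R^{(p)}$, which were studied further in \cite{ACGY}. The $N=4$ algebra is now regarded as a basic example of the chiral algebras attached in \cite{BLL} to four-dimensional $N=2$ superconformal field theories. It corresponds to the gauge group $SL_2$ with one adjoint hypermultiplet. Beem and Rastelli \cite{BR} proposed a common source for the finiteness properties of all these algebras. Their Higgs branch conjecture says that the associated variety $X_V=\Spec V/C_2(V)$ (cf. \cite{Z}, \cite{Ar1}) of the chiral algebra is the Higgs branch of the theory.

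Arakawa \cite{Ar2} proved the conjecture for the theories of class $\mathcal S$ in genus zero. Vertex superalgebras with $N=4$ symmetry were constructed from Hilbert schemes in \cite{AKM}, and associated varieties of finite orbifolds are treated in \cite{Ri}. For a general gauge theory both sides of the conjecture are explicit, but the gauge group does not act freely and generators of the BRST cohomology are not known. It is therefore not clear a priori that $X_V$ has finite dimension.

We now describe our result. Let $G$ be a connected reductive group with Lie algebra $\g$. Let $E$ be a symplectic representation of $G$ with moment map $\mu$, and let $E'$ be an orthogonal representation such that
\begin{equation}\label{anomaly}
\tr_E(\xi\eta)-\tr_{E'}(\xi\eta)=2\tr_{\g}(\xi\eta)\qquad(\xi,\eta\in\g).
\end{equation}
Let $V=V(G,E,E')$ be the relative BRST cohomology of the $\beta\gamma$ system of $E$ tensored with the free fermions of $E'$. Four-dimensional theories correspond to $E'=0$, and the algebras with $E'\ne0$ occur on the boundary of three-dimensional theories \cite{CG}. The Higgs branch is the reduced variety $\Hig=\mu^{-1}(0)\git G$. We assume that the theory can be Higgsed to free fields, in the following sense.
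\begin{itemize}
\item[(H)] There is a point $x\in\mu^{-1}(0)$ with closed orbit whose stabilizer $H$ acts trivially on $\h={\rm Lie}\,H$, on $T=\ker d\mu_x/\g x$ and on $E'$.
\end{itemize}
For $E'=0$ this holds whenever some closed orbit in $\mu^{-1}(0)$ has finite stabilizer. It also holds for $N=4$ Yang--Mills theory with any gauge group. Let $Z$ be the irreducible component of $\Hig$ through the image of $x$. We prove in Theorem \ref{main} that
\begin{quote}
{\it $Z$ is an irreducible component of $X_V$, and every other irreducible component of $X_V$ has dimension strictly smaller than $\dim Z$.}
\end{quote}
In particular $\dim X_V=\dim\Hig$, and the Higgs branch conjecture for $V$ is equivalent to the equidimensionality of $X_V$. Equidimensionality is expected for all simple strongly finitely generated vertex operator algebras of CFT type \cite{AM}. If $H$ is finite, we also show that $V$ is concentrated in ghost number zero. We do not prove the full conjecture: components of smaller dimension are not excluded, and we do not show that $V$ is strongly finitely generated.

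The proof does not use generators of $V$. The invariant bilinear form identifies the dual of $V/C_2(V)$ with the space of vectors on which each field of weight $h$ has a pole of order at most $2h$. We test these vectors against the character of $V/C_2(V)$ given by a general point $x\in Z$. To leading order the correlation functions then describe rational curves of degree two in $Z$ through $x$. These are algebraic versions of the twistor lines of \cite{HKLR}, and a normal bundle computation shows that they depend on at most $\dim Z$ parameters. So one point of $Z$ controls the size of the whole $C_2$--algebra (Theorem \ref{general}).

The description of $V$ by free fields near a general point of the Higgs branch was proposed by Beem, Meneghelli and Rastelli \cite{BMR}, and Proposition \ref{approx} is a formal version of it. The positivity argument in Lemma \ref{cocycles} is a special case of the Hodge theory of BRST complexes from \cite{FGZ} and \cite{BG}. We prove the case we need directly.

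\section{Preliminaries}

In this section we fix our conventions and describe the dual of the $C_2$--algebra.

All vertex superalgebras $V$ in Sections 2--4 are conformal and satisfy
$$V=\bigoplus_{h\in\frac12\Z_{\ge0}}V_h,\qquad \dim V_h<\infty,\qquad V_0=\C\vac .$$
The parity of a vector is not tied to its weight. We write $Y(a,z)=\sum a_{(n)}z^{-n-1}$. For a graded space $U$, let $U_{\le n}$ be the sum of its components of degree at most $n$. We say that $U$ has {\it growth at most $\delta$} if $\dim U_{\le n}=O(n^\delta)$.

Let $C_2(V)$ be the span of the vectors $a_{(-n)}b$ with $n\ge2$. Then $R_V=V/C_2(V)$ is a graded supercommutative algebra with product $[a][b]=[a_{(-1)}b]$. We set $X_V=\Spec R_V$, with its reduced structure. The algebra $R_V$ need not be finitely generated. Irreducible components of $X_V$ correspond to minimal primes $\q$, which are graded. By the dimension of such a component we mean the transcendence degree of $R_V/\q$.

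For $a\in V_h$ put
$$a^{\rm op}_{(n)}=\sum_{m\ge0}\frac1{m!}\,(L(1)^ma)_{(2h-m-n-2)}.$$
We call $V$ {\it self-dual} if it has a non-degenerate invariant bilinear form (cf. \cite{FHL}, \cite{Li}). Different weight spaces are then orthogonal, and for homogeneous vectors
\begin{equation}\label{invariance}
\la a_{(n)}u,v\ra=\varepsilon\,\la u,a^{\rm op}_{(n)}v\ra,
\end{equation}
where $\varepsilon$ is a fourth root of unity depending only on weights and parities.

\begin{lemma}\label{dual}
Assume that $V$ is self-dual.
\begin{enumerate}
\item For every non-zero $v\in V_{\le n}$ there are $h\le n$ and $w\in V_h$ such that $w^{\rm op}_{(-1)}v=\vac$. In particular, $V$ is simple.
\item Let $I$ be a proper graded ideal of $R_V$ with preimage $\widetilde I\subset V$, and let $K_I=\{v\in V\mid\la v,\widetilde I\ra=0\}$. Then $K_I$ and $R_V/I$ have the same graded dimension. For $a\in V_h$ we have $a_{(n)}K_I=0$ if $n\ge2h$, and also if $n=2h-1$ and $[a]\in I$.
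\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v_h$ be the non-zero component of $v$ of largest weight, and choose $w\in V_h$ with $\la w,v_h\ra\neq0$. The operator $w^{\rm op}_{(-1)}$ lowers weights by $h$, so it kills the other components of $v$. By (\ref{invariance}) it sends $v_h$ to a non-zero multiple of $\vac$.

(2) The first assertion follows from non-degeneracy. If $n\ge2h$, then $a^{\rm op}_{(n)}u\in C_2(V)$ for all $u$. If $n=2h-1$, then $a^{\rm op}_{(n)}u\equiv a_{(-1)}u$ modulo $C_2(V)$. In the stated cases we get $\la a_{(n)}v,u\ra=0$ for all $v\in K_I$ and $u\in V$.
\end{proof}

\section{The algebra attached to a point of $X_V$}\label{arcs}

In this section we shall attach a graded supercommutative algebra to a point of $X_V$ and show that it bounds the size of $R_V$.

Let $\varphi:R_V\to\C$ be an algebra homomorphism, considered as a functional on $V$. So $\varphi(a_{(-1)}v)=\varphi(a)\varphi(v)$ and $\varphi(a_{(-n)}v)=0$ for $n\ge2$. We write $a[j]=a_{(j-1)}$. Let $W_k\subset V^*$ be the span of the functionals
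$$\varphi\circ a^1[j_1]\cdots a^r[j_r],\qquad r\ge0,\quad a^i\in V,\quad j_i\ge1,\quad j_1+\dots+j_r\le k,$$
and let $W=\bigcup_kW_k$. For $i,j\ge1$ the commutator formula reads
$$\big[a[i],b[j]\big]=\sum_{l=0}^{i-1}\binom{i-1}{l}(a_{(l)}b)[i+j-1-l].$$
Hence the operators of right composition with the $a[j]$ supercommute on
$$A_\varphi=\bigoplus_{k\ge0}W_k/W_{k-1},$$
and they generate this space from the class of $\varphi$. So $A_\varphi$ is a graded supercommutative algebra with degree zero part $\C$. It is generated by the classes $\bar a[j]\in W_j/W_{j-1}$ of the functionals $\varphi\circ a[j]$. Define
$$a(t)=\varphi(a)+\sum_{j\ge1}\bar a[j]\,t^j\in A_\varphi[[t]].$$

\begin{lemma}\label{arc-hom}
The map $a\mapsto a(t)$ induces an algebra homomorphism $R_V\to A_\varphi[[t]]$.
\end{lemma}

\begin{proof}
The formula for the modes of a normally ordered product gives
\begin{align*}
\varphi\circ(a_{(-1)}b)[j]={}&\varphi(a)\,\varphi\circ b[j]+\varphi(b)\,\varphi\circ a[j]\\
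&+(-1)^{|a||b|}\sum_{i=1}^{j-1}\varphi\circ b[j-i]\,a[i]
\end{align*}
for $j\ge1$. Thus $(a_{(-1)}b)(t)=a(t)b(t)$. Next, $\varphi(L(-1)a)=0$ and $(L(-1)a)[j]=-(j-1)a[j-1]$, so $(L(-1)a)(t)=0$. The vectors $(L(-1)a)_{(-1)}b$ span $C_2(V)$, and the lemma follows.
\end{proof}

Let $I$ be a proper graded ideal of $R_V$. Let $J_I$ be the ideal of $A_\varphi$ generated by the elements $\bar a[j]$, with $a$ homogeneous, such that either $j>2\wt a$, or $j=2\wt a$ and $[a]\in I$.

\begin{proposition}\label{bound}
If $V$ is self-dual, then for all $n$
$$\dim(R_V/I)_{\le n}\le\dim(A_\varphi/J_I)_{\le2n}.$$
\end{proposition}

\begin{proof}
Let $W^0$ be the space of functionals in $W$ which vanish on $K_I$. If $w\in V_h$, then $\varphi\circ w^{\rm op}_{(-1)}\in W_{2h}$. By Lemma \ref{dual}(1), the functionals in $W_{2n}$ separate the vectors of $V_{\le n}$. Therefore
$$\dim(K_I)_{\le n}\le\dim W_{2n}/(W_{2n}\cap W^0)=\dim(A_\varphi/{\rm gr}\,W^0)_{\le2n}.$$
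If $\bar a[j]$ is one of the generators of $J_I$, then $W\circ a[j]\subset W^0$ by Lemma \ref{dual}(2). So $J_I\subset{\rm gr}\,W^0$. Finally, $\dim(K_I)_{\le n}=\dim(R_V/I)_{\le n}$.
\end{proof}

Note that $\varphi$ is not required to vanish on $I$. This is what allows a point on one component of $X_V$ to give information about the other components.

\section{Twistor lines and the growth of $R_V$}

In this section we shall estimate the right hand side in Proposition \ref{bound} when $\varphi$ is a general point of a symplectic variety.

Let $Z$ be an irreducible affine variety of dimension $d>0$ such that $\OO(Z)$ is $\frac12\Z_{\ge0}$--graded and $\OO(Z)_0=\C$. We let $\lambda\in\C^*$ act on $Z$ by $f(\lambda\cdot z)=\lambda^{2h}f(z)$ for $f\in\OO(Z)_h$.

\begin{definition}
We call $Z$ a {\rm symplectic cone} if it has a rational $2$--form $\omega_Z$ which is non-degenerate at a general point, satisfies $\lambda^*\omega_Z=\lambda^2\omega_Z$, and is regular on a resolution of singularities $\widetilde Z\to Z$.
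\end{definition}

The last condition is the one in Beauville's definition of symplectic singularities \cite{Be}.

A {\it twistor line} is a morphism $\sigma:\C\to Z$ such that $f(\sigma(t))$ has degree at most $2h$ for all $h$ and all $f\in\OO(Z)_h$. Twistor lines form an affine variety $\Sigma$. Its coordinates are the coefficients of $f(\sigma(t))$, where $f$ runs over finitely many homogeneous generators of $\OO(Z)$. The map $\widetilde\sigma(u)=u\cdot\sigma(1/u)$ is again polynomial, and we put $\sigma(\infty)=\widetilde\sigma(0)$. So $f(\sigma(\infty))$ is the coefficient of $t^{2h}$ in $f(\sigma(t))$.

\begin{proposition}\label{twistor}
Let $Z$ be a symplectic cone and let $D\subset Z$ be a proper closed subset. For all $x$ in a dense open subset of $Z$ we have
\begin{align*}
\dim\{\sigma\in\Sigma\mid\sigma(0)=x\}&\le d,\\
\dim\{\sigma\in\Sigma\mid\sigma(0)=x,\ \sigma(\infty)\in D\}&\le d-1.
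\end{align*}
\end{proposition}

\begin{proof}
Let $S\subset\Sigma$ be a smooth irreducible locally closed subset such that $\sigma\mapsto\sigma(0)$ is dominant on $S$. It suffices to prove that $\dim S\le2d$, and that $\dim S\le2d-1$ if $\sigma(\infty)\in D$ for all $\sigma\in S$.

Consider the dominant maps $e,\widetilde e:S\times\C\to Z$ given by $e(\sigma,t)=\sigma(t)$ and $\widetilde e(\sigma,u)=\widetilde\sigma(u)$. Since $\widetilde Z\to Z$ is proper and birational, they lift to $\widetilde Z$ outside subsets of codimension two. Hence $e^*\omega_Z$ and $\widetilde e^{\,*}\omega_Z$ are regular on $S\times\C$. Restricting them to vectors tangent to $S$, we get $2$--forms $\Omega(t)$ and $\widetilde\Omega(u)$ on $S$ which depend polynomially on $t$ and $u$. By homogeneity of $\omega_Z$,
$$\Omega(t)=t^2\,\widetilde\Omega(1/t).$$
So $\Omega(t)$ has degree at most two, and its coefficient of $t^2$ is $\widetilde\Omega(0)$.

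Fix a general $\sigma\in S$ and put $U=T_\sigma S$. The derivative of $e$ along $S$ is a linear map $U\to T_{\sigma(t)}Z$. It is surjective for $t=0$, and hence for general $t$. Its kernels extend to a subbundle $\mathcal K$ of the trivial bundle $U\otimes\OO$ on $\mathbb P^1$. The quotient $\mathcal F=(U\otimes\OO)/\mathcal K$ is a globally generated bundle of rank $d$. A vector in the kernel of $U\to H^0(\mathcal F)$ annihilates all coordinates on $\Sigma$, and so it is zero. Therefore
$$\dim S\le\dim H^0(\mathcal F)=\deg\mathcal F+d.$$
The form $\Omega(t)$ at $\sigma$ is a map $\Lambda^2U\otimes\OO\to\OO(2)$. It descends to $\Lambda^2\mathcal F$, where it is non-degenerate for general $t$. Its Pfaffian is a non-zero map $\det\mathcal F\to\OO(d)$. So $\deg\mathcal F\le d$ and $\dim S\le2d$.

Assume now that $\widetilde e(S\times\{0\})\subset D$. The lift of $\widetilde e$ to $\widetilde Z$ is defined at a general point of the divisor $S\times\{0\}$, and its restriction to this divisor is not dominant. Hence $\widetilde\Omega(0)$ has rank smaller than $d$. The Pfaffian then vanishes at $\infty$, which gives $\deg\mathcal F\le d-1$.
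\end{proof}

Assume now that $\OO(Z)=R_V/\p$ for a graded prime ideal $\p$. Each $x\in Z$ gives a homomorphism $\varphi_x:R_V\to\C$, and we write $A_x=A_{\varphi_x}$.

\begin{definition}\label{finite-type}
We say that $V$ is {\rm of finite type along} $Z$ if the following holds for all $x$ in a dense open subset of $Z$:
\begin{itemize}
\item[(F1)] $A_x$ is generated by the coefficients of finitely many series $a(t)$;
\item[(F2)] if $[a]\in\p$, then all coefficients of $a(t)$ are nilpotent.
\end{itemize}
\end{definition}

\begin{theorem}\label{general}
Assume that $V$ is self-dual and of finite type along a symplectic cone $Z=\Spec R_V/\p$ of dimension $d$.
\begin{enumerate}
\item $R_V$ has growth at most $d$. If $I$ is a graded ideal not contained in $\p$, then $R_V/I$ has growth at most $d-1$.
\item $Z$ is an irreducible component of $X_V$, and every other irreducible component has dimension at most $d-1$.
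\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $I$ be a proper graded ideal and let $D\subset Z$ be its zero set. Choose a general $x\in Z$. We may take the elements in (F1) homogeneous, and then only finitely many of their coefficients survive in $A_x/J_I$. So this graded algebra is finitely generated, and its growth is at most the dimension of its spectrum.

Let $\chi:A_x/J_I\to\C$ be a homomorphism. By Lemma \ref{arc-hom} and (F2), the map $a\mapsto\chi(a(t))$ is a homomorphism $\OO(Z)\to\C[[t]]$. By the definition of $J_I$, it is given by a twistor line $\sigma$ with $\sigma(0)=x$ and $\sigma(\infty)\in D$. The line $\sigma$ determines $\chi$. So we have an injective morphism from the spectrum of $A_x/J_I$ to the variety of such lines. By Proposition \ref{twistor} this variety has dimension at most $d$, and at most $d-1$ if $D\ne Z$. Now apply Proposition \ref{bound}.

(2) Let $\q\neq\p$ be a minimal prime. If $\q\not\subset\p$, then $R_V/\q$ has transcendence degree at most $d-1$ by (1). Suppose that $\q\subset\p$. Lift $d$ algebraically independent homogeneous elements of $\OO(Z)$ to the domain $R_V/\q$, and add a non-zero homogeneous element of $\p/\q$. These $d+1$ elements are algebraically independent, which contradicts (1). So $\p$ itself is minimal.
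\end{proof}

\begin{corollary}\label{fg}
Let $V$ be self-dual and strongly finitely generated. If an irreducible component $Z$ of $X_V$ is a symplectic cone, then all other components have smaller dimension.
\end{corollary}

\begin{proof}
Since $R_V$ is finitely generated, (F1) follows from Lemma \ref{arc-hom}. There is $g\notin\p$ such that $g\p$ consists of nilpotent elements. If $g(x)\ne0$, then $g(t)$ is invertible, and so $a(t)$ is nilpotent for $[a]\in\p$. This gives (F2).
\end{proof}

\section{The vertex superalgebra $V(G,E,E')$ and its Higgs branch}

In this section we recall the BRST reduction and prove that the component $Z$ of the Higgs branch is a symplectic cone.

Let $G$, $E$, $E'$ satisfy (\ref{anomaly}). Fix a maximal compact subgroup $G_c\subset G$ and a basis $e_a$ of its Lie algebra which is orthonormal for an invariant inner product. Let $M$ be the $\beta\gamma$ system generated by even fields $u\in E^*$ of weight $\frac12$ with
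$$[u_{(m)},v_{(n)}]=\{u,v\}\,\delta_{m+n,-1}.$$
We identify $\OO(E)$ with the subspace of $M$ generated from $\vac$ by the operators $u_{(-1)}$. Let $F$ be the Clifford vertex superalgebra generated by odd fields $\psi\in E'$ of weight $\frac12$. The action of $e_a$ on $M\otimes F$ is the zero mode of the current $J_a=\mu_a+J_a^F$. Here $\mu_a\in\OO(E)$ is the component of the moment map, and $J_a^F$ is quadratic in the fermions. By (\ref{anomaly}),
\begin{equation}\label{affine}
[J_{\xi,(m)},J_{\eta,(n)}]=J_{[\xi,\eta],(m+n)}-m\,\delta_{m+n,0}\tr_\g(\xi\eta).
\end{equation}

Let $\Lambda$ be the $bc$ system of $\g$, with fields $b_a$ and $c^a$ of weights $1$ and $0$ and with currents $J_a^{\rm gh}$. The BRST differential on $\CC=M\otimes F\otimes\Lambda$ is
$$Q=\sum_a\big(c^aJ_a+\tfrac12c^aJ_a^{\rm gh}\big)_{(0)}.$$
It satisfies $Q^2=0$ and $Qb_a=J_a+J_a^{\rm gh}$, and it kills the conformal vector (cf. \cite{FGZ}, \cite{BLL}). For a reductive subgroup $H\subset G$ we have the subcomplex
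$$\CC_H=\{w\in\CC\mid w\mbox{ is $H$--invariant},\ b_{\xi,(0)}w=0\mbox{ for }\xi\in\h\},$$
which is also a vertex subalgebra. By definition
$$V=V(G,E,E')=H^\bullet(\CC_G,Q).$$

\begin{lemma}\label{selfdual}
$V$ is self-dual, and $V_0=\C\vac$.
\end{lemma}

\begin{proof}
The algebra $\CC_G$ consists of the $G$--invariants in the free field algebra generated by $u$, $\psi$, $b_a$ and $\partial c^a$. That algebra has finite-dimensional weight spaces, has weight zero part $\C\vac$, and is self-dual. Since $G$ is reductive, the same is true for $\CC_G$. By (\ref{invariance}), $\la w,v\ra$ is, up to the factor $\varepsilon$, the coefficient of $\vac$ in $w^{\rm op}_{(-1)}v$. The derivation $Q$ commutes with $L(1)$, preserves weights and kills $\vac$. So $Q$ is its own adjoint up to signs, and the form induces a non-degenerate invariant form on the cohomology.
\end{proof}

Let $x\in\mu^{-1}(0)$. The fields $\widetilde u=u-u(x)\vac$ satisfy the same relations as the fields $u$. Giving the generators $\widetilde u,\psi,b_a,c^a$ the degree $\frac12$, we obtain a new grading $\CC=\bigoplus_{\Delta\ge0}\CC^\Delta$ with
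\begin{equation}\label{x-grading}
\CC^0=\C\vac,\qquad \CC^\Delta_{(n)}\CC^{\Delta'}\subset\CC^{\Delta+\Delta'-n-1}.
\end{equation}
We call it the {\it grading at $x$}. Since $\mu(x)=0$, we have $\mu_a(u)=d\mu_{a,x}(\widetilde u)+\mu_a(\widetilde u)$. Hence
\begin{equation}\label{Q0}
Q=Q_0+Q_{1/2},\qquad Q_0=\sum_a\big(c^a\,d\mu_{a,x}(\widetilde u)\big)_{(0)},
\end{equation}
where $Q_i$ has degree $i$.

Let $\varphi_x:\CC\to\C$ be the projection onto $\CC^0$. It evaluates $\OO(E)$ at $x$ and kills all monomials which contain a derivative or an odd generator. So it is a homomorphism on $\CC/C_2(\CC)$. By (\ref{Q0}) we have $\varphi_x\circ Q=0$. We therefore get a graded homomorphism
\begin{equation}\label{ev}
R_V\to\OO(\Hig),\qquad[w]\mapsto\big(x\mapsto\varphi_x(w)\big).
\end{equation}

From now on $x$ is a point as in (H), and we assume that $d=\dim T>0$. The group $H$ is reductive because $Gx$ is closed.

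\begin{proposition}\label{higgs}
The scheme $\mu^{-1}(0)$ is smooth at $x$. Let $N$ be its irreducible component through $x$. Then $Z=N\git G$ is an irreducible component of $\Hig$ and a symplectic cone of dimension $d$. Every point in a dense open subset $Z^\circ\subset Z$ is the image of a point of $N$ which satisfies {\rm(H)}.
\end{proposition}

\begin{proof}
The image of $d\mu_x$ is $\h^\perp$. So $\mu$ restricts to a map $E^H\to(\h^\perp)^H$ which is a submersion at $x$. Thus $E^H\cap\mu^{-1}(0)$ is smooth at $x$, with tangent space $(\ker d\mu_x)^H$. The differential of the action map $G\times(E^H\cap\mu^{-1}(0))\to\mu^{-1}(0)$ at $(1,x)$ has image $\g x+(\ker d\mu_x)^H$. This is all of $\ker d\mu_x$, since $H$ acts trivially on $T$. Hence the dimension of $\mu^{-1}(0)$ at $x$ equals that of its tangent space, which proves smoothness.

Now we apply Luna's slice theorem \cite{Lu} at $x$. The slice has tangent space $T$, so $H$ acts trivially on it. Hence $x$ has a smooth saturated neighbourhood $N^\circ\subset N$ in $\mu^{-1}(0)$ which is a fibration by closed orbits $G/H$ over a smooth open subset $Z^\circ\subset\Hig$ of dimension $d$. All points of $N^\circ$ satisfy (H). The symplectic form $\omega_E$ of $E$, restricted to $N^\circ$, descends to a symplectic form $\omega_Z$ on $Z^\circ$. Linear functions on $E$ have weight $\frac12$, so $\lambda^*\omega_Z=\lambda^2\omega_Z$.

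It remains to show that $\omega_Z$ is regular on a resolution $\widetilde Z$, which we choose to be an isomorphism over $Z^\circ$. Let $N'$ be the closure of $N^\circ$ in $N\times_Z\widetilde Z$. The map $N\times_Z\widetilde Z\to\widetilde Z$ is a good quotient by $G$, so it sends closed $G$--stable subsets to closed subsets. Hence $N'$ surjects onto $\widetilde Z$. Let $Y$ be a resolution of $N'$ and let $\pi:Y\to\widetilde Z$ be the resulting surjection. The form $\pi^*\omega_Z$ is a pull-back of $\omega_E$, so it is regular.

Every prime divisor of $\widetilde Z$ is dominated by a prime divisor of $Y$. Near a general point of the latter, $\pi$ is given in analytic coordinates by $(y_1,\dots,y_n)\mapsto(y_1^k,y_2,\dots,y_d)$ with $k\ge1$. Under such a map, a form with a pole along the divisor pulls back to a form with a pole. So $\omega_Z$ has no poles.
\end{proof}

\section{A free field approximation of $V(G,E,E')$}

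In this section we shall construct finitely many cocycles which generate $V$ to any given order in the grading at $x$.

Choose a $G_c$--invariant Hermitian product on $E^*$ of the form $(u|v)=\{\jmath u,v\}$, where $\jmath$ is a quaternionic structure commuting with $G_c$. Choose also a $G_c$--stable Euclidean real form of $E'$. Then $M\otimes F$ has a positive definite Hermitian product with adjoints
$$(u_{(-n-1)})^*=(\jmath u)_{(n)},\quad(u_{(n)})^*=-(\jmath u)_{(-n-1)},\quad(\psi_{(-n-1)})^*=\psi_{(n)}$$
for $n\ge0$ and real $\psi$. Let $P_a$ be the part of $J_{a,(-1)}$ which is quadratic in the operators $u_{(-1)}$. On $\OO(E)$ it is the multiplication by $\mu_a$. Let $N_a$ be the remaining part. We have $\jmath\mu_a=\mu_a$. Every bosonic term of $N_a$ contains exactly one annihilation operator, and $(J^F_{a,(-1)})^*=-J^F_{a,(1)}$. Therefore
\begin{equation}\label{adjoint}
J_{a,(-1)}=P_a+N_a,\qquad J_{a,(1)}=P_a^*-N_a^*.
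\end{equation}
The operators $N_a^*$ and $J_{a,(n)}$, $n\ge2$, vanish on $\OO(E)$.

We call a polynomial {\it harmonic} if it is killed by all $P_a^*$, i.e., if it is orthogonal to the ideal generated by the $\mu_a$. By a {\it covariant} we mean a $G$--equivariant polynomial map from $E$ to a $G$--module $U$. Orthogonal projection replaces a covariant by one with harmonic components and the same restriction to $\mu^{-1}(0)$. Since $Gx$ is closed, every vector of $U^H$ is the value at $x$ of a harmonic covariant.

\begin{lemma}\label{cocycles}
The following elements of $\CC_G$ are cocycles.
\begin{enumerate}
\item Harmonic invariants $f\in\OO(E)^G$. In particular, {\rm(\ref{ev})} is surjective.
\item The elements $\sum_kg^k\psi_k$ and $\sum_ag_a\partial c^a$, where $g$ is a harmonic covariant with values in $E'$ or $\g^*$, respectively, and $\psi_k$ is a basis of $E'$.
\item For every $\xi\in\h$, an element $\sum_ag^ab_a$ for a suitable covariant $g:E\to\g$ with $g(x)=\xi$.
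\end{enumerate}
\end{lemma}

\begin{proof}
Since $Q$ preserves $\CC_G$, all terms containing an undifferentiated $c^a$ cancel when we apply $Q$ to these elements. In (1) and (2) each remaining term contains an operator $J_{a,(n)}$, $n\ge1$, applied to a harmonic polynomial or to a single fermion. So these terms vanish. For an element as in (3), the remaining terms are $\sum_aJ_{a,(-1)}g^a$ and terms involving the vectors $J_{a,(1)}g^b$. We shall find $g$ for which all of them are zero.

Let $\mathcal S$ be the $\OO(E)$--module of polynomial maps $g:E\to\g$ with $\sum_a\mu_ag^a=0$. Differentiating this equation shows that $g(x)\in\h$ for $g\in\mathcal S$. Conversely, let $\xi\in\h$. Since $\mu^{-1}(0)$ is smooth at $x$, its ideal is locally generated by the functions $\mu_\eta$, where $\eta$ runs over a basis of a complement of $\h$. So locally $\mu_\xi=\sum k^\eta\mu_\eta$, and $k^\eta(x)=0$ because $d\mu_{\xi,x}=0$. Clearing denominators, we get $g\in\mathcal S$ with $g(x)=\xi$.

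Thus the restrictions of elements of $\mathcal S$ to the closed orbit $Gx$ are exactly the sections of $G\times_H\h$. Since $G$ is reductive and $\h^H=\h$, we can take $g$ to be a covariant. Next we project $g$ orthogonally to the maps of the form $g^a=\sum_b\mu_bk^{ab}$ with $k^{ab}=-k^{ba}$. These maps lie in $\mathcal S$ and vanish at $x$. We obtain a covariant with $g(x)=\xi$ and
\begin{equation}\label{koszul}
\sum_aP_ag^a=0,\qquad P_a^*g^b=P_b^*g^a.
\end{equation}

Equivariance gives $\sum_bJ_{[e_a,e_b],(0)}g^b=\sum_b\tr_\g(e_ae_b)\,g^b$. By (\ref{affine}) this means that
$$\sum_bJ_{a,(1)}J_{b,(-1)}g^b=\sum_bJ_{b,(-1)}J_{a,(1)}g^b.$$
We take the Hermitian product with $g^a$ and sum over $a$. Using (\ref{adjoint}) and (\ref{koszul}) we get
$$-\Big\|\sum_aN_ag^a\Big\|^2=\sum_{a,b}(P_b^*g^a\,|\,P_a^*g^b)=\sum_{a,b}\|P_a^*g^b\|^2.$$
So both sides vanish. Hence $\sum_aJ_{a,(-1)}g^a=0$ and $J_{a,(1)}g^b=0$.
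\end{proof}

Choose harmonic invariants $f^1,\dots,f^d$ which vanish at $x$ and give local coordinates on $Z^\circ$. Their differentials at $x$ restrict to a basis of $T^*$. Choose also odd cocycles $\theta^1,\dots,\theta^m$ from Lemma \ref{cocycles}(2),(3) such that the values $g(x)$ of the corresponding covariants give bases of $E'$, of $\h^*$ (by restriction) and of $\h$. Let $\mathcal P\subset\CC_G$ be the space obtained from $\vac$ by applying the operators $f^i_{(-n)}$ and $\theta^k_{(-n)}$, $n\ge1$. It consists of cocycles.

\begin{proposition}\label{approx}
For every cocycle $w\in\CC_H$ and every $\Delta$ there are $p\in\mathcal P$ and $y\in\CC_H$ such that
$$w-p-Qy\in\CC^{\ge\Delta}.$$
\end{proposition}

\begin{proof}
The subcomplex $\CC_H$ is graded for the grading at $x$, because $H$ fixes $x$. Consider $\CC$ as the free supercommutative algebra on the creation operators. Then $Q_0$ is the derivation which acts on the $n$-th derivatives of the generators $b,\widetilde u,c$ by the linear complex
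$$\g\longrightarrow E^*\longrightarrow\g^*$$
and which kills the fermions $\psi$. Up to signs, the first map is $\xi\mapsto d\mu_{\xi,x}$ and the second is dual to $\xi\mapsto\xi x$. The cohomology spaces of this complex are $\h$, $T^*$ and $\h^*$. The condition $b_{\xi,(0)}w=0$, $\xi\in\h$, replaces $\g^*$ by $\h^\perp$ for $n=0$, and this removes one copy of $\h^*$.

By (H) the group $H$ acts trivially on all these spaces and on $E'$. Hence $H^\bullet(\CC_H,Q_0)$ is the free supercommutative algebra on $T^*$, $E'$, the fields $b$ along $\h$, the fields $\partial c$ along $\h^*$, and all their derivatives. These generators are the classes of the lowest components of the $f^i$ and $\theta^k$. By (\ref{x-grading}), every homogeneous class in $H^\bullet(\CC_H,Q_0)$ of degree $\delta$ is represented by the degree $\delta$ component of an element of $\mathcal P\cap\CC^{\ge\delta}$.

The lowest component of a $Q$--cocycle is $Q_0$--closed. So we can raise its degree by subtracting an element of $\mathcal P$ and a $Q$--coboundary. The assertion follows by induction.
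\end{proof}

\section{The associated variety of $V(G,E,E')$}

By Lemma \ref{cocycles}(1) we have closed embeddings $Z\subset\Hig\subset X_V$. We can now prove our main result.

\begin{theorem}\label{main}
Assume that $(G,E,E')$ satisfies {\rm(\ref{anomaly})} and {\rm(H)}, with $d=\dim Z>0$. Let $V=V(G,E,E')$.
\begin{enumerate}
\item $R_V$ has growth at most $d$. If $I$ is a graded ideal of $R_V$ which does not vanish on $Z$, then $R_V/I$ has growth at most $d-1$.
\item $Z$ is an irreducible component of $X_V$, and all other irreducible components have dimension at most $d-1$. In particular,
$$\dim X_V=\dim\Hig.$$
\item If $H$ is finite, then $H^i(\CC_G,Q)=0$ for all $i\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{selfdual}, Proposition \ref{higgs} and Theorem \ref{general}, for (1) and (2) it suffices to check (F1) and (F2) at a point $x\in N$ which satisfies (H).

Let $w\in\CC_G$ be a cocycle and let $\Delta$ be a positive integer. By Proposition \ref{approx} we can write
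$$w=p+Qy+w',\qquad p\in\mathcal P,\quad w'\in\CC^{\ge\Delta}.$$
Let $v\in\CC_G$ be a cocycle and let $0\le j<\Delta$. The vector $(Qy)[j]v$ is a coboundary in $\CC$, and $w'[j]v\in\CC^{\ge\Delta-j}$ by (\ref{x-grading}). The functional $\varphi_x$ kills both. So $\varphi_x\circ w[j]=\varphi_x\circ p[j]$ on $V$. Let $p_0(f,\theta)$ be the part of $p$ which involves only the operators $f^i_{(-1)}$ and $\theta^k_{(-1)}$. By Lemma \ref{arc-hom},
\begin{equation}\label{congruence}
w(t)\equiv p_0\big(f(t),\theta(t)\big)\pmod{t^\Delta}.
\end{equation}
Since $\Delta$ is arbitrary, $A_x$ is generated by the coefficients of the $f^i(t)$ and $\theta^k(t)$. This proves (F1).

Assume now that $[w]$ vanishes on $Z$. For $x'\in N$ we get
$$0=\varphi_{x'}(w)=p_0(f(x'),0)+\varphi_{x'}(w').$$
The last term is a polynomial in $x'$ which vanishes to order at least $2\Delta$ at $x$. The functions $f^i$ are part of a system of local coordinates on $N$ centered at $x$. Hence $p_0(f,0)$ has no terms of degree smaller than $2\Delta$. We have $f^i(t)\in tA_x[[t]]$. So (\ref{congruence}) shows that the first $\Delta$ coefficients of $w(t)$ lie in the ideal generated by the coefficients of the $\theta^k(t)$. These are odd, and so every element of this ideal is nilpotent. This proves (F2).

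Finally, let $H$ be finite. Then $\mathcal P$ lies in ghost number zero. Let $w\in\CC_G$ be a cocycle of non-zero ghost number. By Proposition \ref{approx}, $w$ is cohomologous in $\CC$ to an element of $\CC^{\ge\Delta}$ for every $\Delta$. Hence $\varphi_x(a_{(n)}w)=0$ for all cocycles $a$ and all $n$. By Lemma \ref{dual}(1) the class of $w$ in $V$ is zero, which proves (3).
\end{proof}

\begin{corollary}
Under the assumptions of Theorem \ref{main}, the following are equivalent:
\begin{enumerate}
\item $X_V=\Hig$ and this variety is irreducible;
\item $X_V$ is equidimensional.
\end{enumerate}
They hold if $V$ is strongly finitely generated and every irreducible component of $X_V$ is a symplectic cone.
\end{corollary}

\begin{proof}
By Theorem \ref{main}(2), both conditions say that $X_V=Z$. For the last assertion, apply Corollary \ref{fg} to two different components: each would have smaller dimension than the other.
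\end{proof}

\section{Examples and remaining questions}

We shall list some theories to which Theorem \ref{main} applies, and then indicate where our method stops.

Let $E'=0$, and assume that $\mu^{-1}(0)$ contains a closed orbit with finite stabilizer. Then $\mu^{-1}(0)$ is smooth along this orbit, and a general point of a Luna slice satisfies (H). So for every such theory the BRST cohomology is concentrated in ghost number zero, and
$$\dim X_V=\dim E-2\dim G.$$
An example is conformal QCD with $G=SL_n$ and $E=T^*{\rm Hom}(\C^{2n},\C^n)$. Here we take $x=(q,0)$ with $q$ of rank $n$, and we get $\dim X_V=2n^2+2$. Another is $G=Sp_{2n}$ with $E=\C^{2n}\otimes\C^{4n+4}$. Here $x$ is an injective map $\C^{2n}\to\C^{4n+4}$ with isotropic image, and $\dim X_V=4n^2+6n$.

For $N=4$ Yang--Mills theory we have $E=\g\oplus\g$. We take $x=(s,0)$ with $s$ regular semisimple. Then $H$ is a maximal torus and $T=\h\oplus\h$, so (H) holds.

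For an example with fermions, let $G=GL_n$ and $E=T^*{\rm Hom}(\C^k,\C^n)$ with $k\ge2n$. Condition (\ref{anomaly}) holds when $E'$ is the sum of $k-2n$ copies of $\C^n\oplus(\C^n)^*$ and two copies of $\det\oplus\det^{-1}$. A pair $(q,\widetilde q)$ of maps of rank $n$ with $q\widetilde q=0$ has a closed orbit and trivial stabilizer.

When $\Hig$ is irreducible, Theorem \ref{main} reduces the Higgs branch conjecture to the absence of components of smaller dimension. This question, and the strong finite generation of $V$, are not settled by counting twistor lines. Indeed, there can be non-constant twistor lines through a general point with $\sigma(\infty)=0$. If $\OO(Z)$ has only integer weights, they include the lines given by $f(\sigma(t))=(1+ct)^hf(x)$ for $f\in\OO(Z)_h$. To go further one would have to use relations which are not visible in the ideal $J_I$ of Section \ref{arcs}.

\end{document}
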